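# Completely rational conformal nets and unitary C₂-cofinite vertex operator algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the vertex operator algebra (VOA) of a completely rational conformal net is $C_2$-cofinite, and that every simple unitary $C_2$-cofinite VOA is strongly local and rational. Together with the known passage from strongly rational unitary VOAs to nets, this proves Kawahigashi's conjecture that the two classes are in bijection. In particular, the characters of every completely rational net are modular.

## 1. Introduction

A conformal net is *completely rational* [KLM] if the index $\mu$ of its two-interval inclusion is finite. The other conditions in the original definition are then automatic [MTW, LX]. A VOA $V$ is *$C_2$-cofinite* [Z] if $C_2(V)=\operatorname{span}\{a_{(-2)}b\}$ has finite codimension. Kawahigashi [K] conjectured that completely rational nets correspond bijectively to simple unitary $C_2$-cofinite VOAs, with the same representation categories and characters.

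The best previous results are the following.

- Carpi, Kawahigashi, Longo and Weiner [CKLW] constructed a net from each strongly local unitary VOA. Henriques and Tener [HT1, HT2, HT3] proved that every net $\mathcal A$ arises in this way, from a VOA $V_{\mathcal A}$.
- After work on families of examples by Wassermann, Tener and Gui [Wa, T2, G], the preprint [O] proved that every unitary *strongly rational* VOA gives a completely rational net with the same representation category. For a simple unitary VOA, strongly rational means $C_2$-cofinite and rational.
- Wang and Yang [WY], building on McRae [Mc], characterized rationality of a $C_2$-cofinite VOA by a modular property of its vacuum trace function.

To my knowledge, the following two implications were open.

**Theorem A.** *If $\mathcal A$ is a completely rational conformal net, then $V_{\mathcal A}$ is $C_2$-cofinite.*

**Theorem B.** *Every simple unitary $C_2$-cofinite VOA is strongly local and rational.*

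**Corollary C.** *The map $\mathcal A\mapsto V_{\mathcal A}$ is a bijection between isomorphism classes of completely rational nets and of simple unitary $C_2$-cofinite VOAs. Corresponding objects have braided equivalent representation categories and the same characters.*

*In particular, a completely rational net has rational central charge $c$, and the characters of its irreducible sectors converge and span an $SL_2(\mathbb Z)$-invariant space. If $\mu=1$, then $c\in8\mathbb Z$.*

*Proof.* By Theorems A and B, a completely rational net has a strongly rational VOA. Conversely, a simple unitary $C_2$-cofinite VOA is strongly rational by Theorem B, so its net is completely rational by [O]. The equivalence in [O] realizes each sector on the completion of the corresponding module, with the same $L_0$. The last assertions are then the known statements for strongly rational VOAs [Z, DLM]. ∎

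**Method.** The key idea comes from Tener [T1]: local observables are states inserted into holes of a possibly degenerate surface, and the resulting maps are bounded. We use this dictionary in both directions.

For Theorem A, we replace a local observable by an inserted state. The size of its localization region then becomes a complex variable. This shows that local operations can extract very little energy from a vector orthogonal to $C_2(V)$. Finite index, on the other hand, lets us extract a fixed fraction of the energy.

For Theorem B, we bound the operator of a pinched annulus with one insertion, which produces a net. The net supplies reflection positivity on the torus, and this rules out logarithmic modules.

Theorems A and B use the recent preprints [HT1, HT2, HT3] and [WY], through statements (Q1), (Q2) and (Q4) below. They do not use [O].

## 2. Setting

Nets are irreducible and diffeomorphism covariant, as in [CKLW, §3], and $U$ denotes the representation of $\operatorname{Diff}(S^1)$. We use Haag duality, the Reeh–Schlieder and Bisognano–Wichmann theorems, and the split property [MTW] freely. The algebra of a union of arcs is the algebra generated by those of its components.

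Let $V=\bigoplus_{n\ge0}V_n$ be a simple unitary VOA, with vacuum $\Omega$, PCT operator $\theta$ and completion $H$. Inner products are linear in the second variable. Let $P_E$ be the projection onto $V_{\le E}$. For $a\in V_d$ write
$$Y(a,z)=\sum_m a_{(m)}z^{-m-1}=\sum_m a_mz^{-m-d},$$
and extend $a\mapsto a_m$ linearly. The adjoint of $a_m$ is $(a^*)_{-m}$, where $a^*=\theta e^{L_1}(-1)^{L_0}a$. The map $a\mapsto a^*$ preserves each $V_{\le d}$. Let $\mathbb D$ be the closed unit disc.

**(Q1)** ([HT1] and [HT3, Theorem 5.11].) Conformal nets correspond bijectively to strongly local simple unitary VOAs. In particular, the smeared fields of $V_{\mathcal A}$ satisfy polynomial energy bounds and are affiliated with the local algebras. Moreover, $V$ is strongly local if and only if, for every $u\in V$, the map $V\to H$ given by
$$v\mapsto Y\big((1/3)^{L_0}v,\,2/3\big)u$$
is bounded.

**(Q2)** ([HT2, Theorems A and B and the appendix].) Let $V=V_{\mathcal A}$. Then $r^{L_0}$ is trace class for $0<r<1$. If the closed discs $z_j+r_j\mathbb D\subset\mathbb D$ are disjoint, then
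$$a_1\otimes\dots\otimes a_k\mapsto Y(r_1^{L_0}a_1,z_1)\cdots Y(r_k^{L_0}a_k,z_k)\Omega,$$
defined by analytic continuation, extends to a bounded map $H^{\otimes k}\to H$. This is the general form of the boundedness theorem of [T1].

For a Möbius map $g(z)=g(0)+\lambda z/(1-\kappa z)$, put
$$a[g]=Y(\lambda^{L_0}e^{\kappa L_1}a,\,g(0)).$$
Let $\mathcal C(a_1[g_1],\dots,a_k[g_k])$ be the rational vacuum correlation function of these insertions. It is unchanged when every $g_j$ is replaced by $hg_j$, for a Möbius map $h$ [FHL]. It therefore also makes sense when some $g_j(0)=\infty$. With $\iota(z)=1/z$, we have
$$a[g(r\,\cdot)]=(r^{L_0}a)[g],\qquad \langle u,v\rangle=\mathcal C\big((\theta u)[\iota],v[\mathrm{id}]\big).$$
Automorphisms of $\mathbb D$ act unitarily on $H$. So (Q2) implies that, for $V=V_{\mathcal A}$, *the functional $\mathcal C$ is bounded on $H^{\otimes k}$ whenever the discs $g_j(\mathbb D)$ are disjoint.*

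## 3. Local observables as inserted states

In this section $\mathcal A$ is any net and $V=V_{\mathcal A}$. Related uses of complex analysis in a scaling parameter appear in [FJ, MTW].

Let $I$ be the upper half circle, let $\mathcal M=\mathcal A(I)$, and let $\Delta,J$ be the modular objects of $(\mathcal M,\Omega)$. For $X$ in the von Neumann tensor power $\mathcal M^{\otimes p}$, put
$$\xi(X)=(\Delta^{1/4})^{\otimes p}X\Omega^{\otimes p},\qquad \omega(X)=\langle\Omega^{\otimes p},X\Omega^{\otimes p}\rangle .$$
Then $\|\xi(X)\|\le\|X\|$.

For $\zeta\in S^1$ and $0<r\le1$, define
$$g_{\zeta,r}(z)=\zeta\,\frac{1-irz}{1+irz},\qquad h_{\zeta,r}=g_{\zeta,r}\circ g_{i,1}^{-1}.$$
The map $g_{\zeta,r}$ sends $(-1,1)$ onto the arc $I_{\zeta,r}$ with centre $\zeta$ and half-length $2\arctan r$. The map $h_{\zeta,r}$ is an automorphism of $\mathbb D$ sending $I$ onto $I_{\zeta,r}$. For $r<1$, the disc $g_{\zeta,r}(\mathbb D)$ is orthogonal to $S^1$ and lies in the closed sector over this arc.

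Let $Z=\{\zeta_1,\dots,\zeta_p\}\subset S^1$. Call $r\in(0,1/2]$ *admissible* if the discs $g_{\zeta_j,r}(\mathbb D)$ are disjoint. For such $r$, the split property gives an isomorphism
$$\alpha_{Z,r}:\mathcal M^{\otimes p}\to\mathcal A\Big(\bigcup_jI_{\zeta_j,r}\Big),\qquad x_1\otimes\dots\otimes x_p\mapsto\prod_j\operatorname{Ad}U(h_{\zeta_j,r})(x_j).$$

**Lemma 1.** *For $u,v\in V$ and admissible $r$,*
$$\langle u,\alpha_{Z,r}(X)v\rangle=\mathcal C\big((\theta u)[\iota],\ \xi(X)[g_{\zeta_1,r},\dots,g_{\zeta_p,r}],\ v[\mathrm{id}]\big).\tag{1}$$

The right side is defined because the discs carrying $u$ and $v$ can be shrunk.

*Proof.* Let $\mathcal P$ be the span of the smeared fields $y=\int_If(z)Y(a,z)\,dz$, where $a$ is quasi-primary of weight $d$ and $f\in C_c^\infty(I)$. The map $k=g_{i,1}^{-1}$ is the dilation flow of $I$ at imaginary time, and the Bisognano–Wichmann theorem gives
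$$\Delta^{1/4}y\Omega=\int_If(z)\,k'(z)^d\,Y(a,k(z))\Omega\,dz.\tag{2}$$
Continuing the flow to $\Delta^{1/2}$, where it becomes $z\mapsto1/z$, also shows that $J=\theta$.

By (2), inserting $\Delta^{1/4}y\Omega$ through $g_{\zeta,r}$ amounts to inserting the smeared field $\operatorname{Ad}U(h_{\zeta,r})(y)$. The subspace $\mathcal P\Omega$ is dense and $\Delta^{it}$-invariant, so it is a core for $\Delta^{1/4}$.

Choose two separated arcs outside the discs, and smeared quasi-primary fields $y',y''$ supported in them. Consider (1) for $X=x_1\otimes\dots\otimes x_p$, with $u,v$ replaced by $y'\Omega,y''\Omega$ and with the corresponding smeared insertions on the right. If all $x_j\in\mathcal P$, both sides are the same smeared rational function.

By locality and affiliation, the $j$th factor on the left can be moved onto $\Omega$, and all other factors across the inner product. So the left side is continuous in $x_j\Omega$ when the other factors are fixed. The right side is continuous in $\Delta^{1/4}x_j\Omega$. Using the core, we can replace the $x_j$ one at a time by arbitrary elements of $\mathcal M$.

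Next take $u=Y(b',w')\Omega$ and $v=Y(b,w)\Omega$, with $b,b'$ quasi-primary. Both sides are holomorphic in $w$ and antiholomorphic in $w'$ on the open unit disc minus the discs $g_{\zeta_j,r}(\mathbb D)$. This set is connected. We have just shown that the distributional boundary values agree on the two chosen arcs. Applying boundary uniqueness in each variable, the functions agree.

Taylor expansion at $w=w'=0$ gives all $u,v\in V$. Finally, both sides of (1) are $\sigma$-weakly continuous in $X$. ∎

**Proposition 2.** *Let $s$ be admissible for $Z$. There is a constant $C=C(Z,s)$ with the following property. For unit vectors $u,v\in V_{\le n}$, the function $F(r)=\langle u,\alpha_{Z,r}(X)v\rangle$ extends continuously to $|r|\le s$, holomorphically in the interior, and*
$$|F(r)|\le e^{(8n+C)|r|}\,\|X\|.\tag{3}$$
*Its Taylor coefficient $F_d$ is the right side of (1) with $r=1$ and with $\xi(X)$ replaced by its component of total weight $d$.*

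It is essential below that the coefficient $8$ does not depend on $Z$.

*Proof.* Define the extension by inserting $(r/s)^{L_0}\xi(X)$ through the maps $g_{\zeta_j,s}$. This gives the formula for $F_d$.

The discs $g_{\zeta_j,s}(\mathbb D)$ lie in $e^{-3s}<|z|<e^{3s}$. Shrinking the discs of $u$ and $v$ by the factor $e^{-3s}$, we obtain from (Q2)
$$|F(r)|\le Ke^{6sn}\|X\|\qquad(|r|\le s),$$
where $K=K(Z,s)\ge1$.

For $0<r\le s$, clearly $|F(r)|\le\|X\|$. The same bound holds for negative $r$. Indeed, let $\Pi=(-1)^{L_0}$ and $X'=\Pi JX^*J\Pi\in\mathcal M^{\otimes p}$. Since $\Pi\Delta\Pi=\Delta^{-1}$, we have $\Pi\xi(X)=\xi(X')$, and $\|X'\|=\|X\|$.

In either half disc, the harmonic measure of the semicircle at $r$ is
$$\frac2\pi\Big|\arg\frac{s+r}{s-r}\Big|\le\frac{4|r|}{\pi s}.$$
The two-constants theorem gives (3), since $24/\pi<8$. ∎

The next result says that a state of energy $n$ looks like the vacuum at distances $O(1/n)$.

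**Proposition 3.** *For every $Z$ and every $R>0$,*
$$\sup\big\{|\langle v,\alpha_{Z,r}(X)v\rangle-\omega(X)|:\ v\in V_n,\ \|v\|=1,\ \|X\|\le1,\ 0<r\le R/n\big\}$$
*tends to $0$ as $n\to\infty$.*

*Proof.* Take $u=v$, so that $F_0=\omega(X)$. Let $\varepsilon_d(n)$ be the supremum of $n^{-d}|F_d|$ over these $v$ and $X$. Apply Cauchy's estimate on $|r|=\rho/n$. For $n$ large, depending only on $\rho$ and $Z$, it gives
$$\varepsilon_d(n)\le e^{9\rho}\rho^{-d}\quad\text{for all }d.\tag{4}$$
The quantity to be estimated is at most $\sum_{d\ge1}\varepsilon_d(n)R^d$. By (4) with $\rho=2R$ and dominated convergence, it suffices to show $\varepsilon_d(n)\to0$ for each $d\ge1$.

At the cost of a constant factor, assume $X=X^*$, $\omega(X)=0$ and $\|X\|\le1$. Fix an integer $L\geq 1$, and let $Z_L$ be a union of $L$ disjoint rotated copies of $Z$. For $-1\le t\le1$, put
$$X_t=(1+itX/\sqrt L)^{\otimes L}.$$
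Then $\|X_t\|\le2$. By (4) for $Z_L$, we have $|F_d(X_t)|\le2e^9n^d$ for large $n$, uniformly in $v$, $X$ and $t$.

Since $\xi(X)$ has no component of weight zero, $F_d(X_t)$ is a polynomial in $t$ of degree at most $d$. Since $v$ is an eigenvector of rotations, its linear coefficient is $i\sqrt L\,F_d(X)$. All norms on polynomials of degree at most $d$ are equivalent, so
$$\limsup_n\varepsilon_d(n)\le C_d/\sqrt L,$$
where $C_d$ depends only on $d$. Let $L\to\infty$. ∎

## 4. Proof of Theorem A

We need a standard reordering argument (compare [GN]).

**Lemma 4.** *Let $w=a^1_{(m_1)}\cdots a^k_{(m_k)}\Omega$, with each $a^j$ homogeneous. If $\operatorname{wt}w>\sum_j\operatorname{wt}a^j$, then $w\in C_2(V)$.*

*Proof.* The hypothesis forces some $m_j\le-2$. Moving that mode to the left gives an element of $C_2(V)$, plus commutator terms. By the commutator formula, these are monomials of the same weight with fewer factors and smaller $\sum_j\operatorname{wt}a^j$. Induct on $k$. ∎

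Suppose that $\mathcal A$ has $\mu<\infty$ but $V=V_{\mathcal A}$ is not $C_2$-cofinite. Since $C_2(V)$ is graded, there are unit vectors $v_n\in V_n$ orthogonal to $C_2(V)$ for infinitely many $n$. All limits below are along these $n$.

We apply Section 3 to $\mathcal B=\mathcal A\otimes\mathcal A$, whose VOA is $V\otimes V$ [CKLW, Corollary 8.2]. Put
$$\eta_n=v_n\otimes\Omega,\qquad L'=L_0\otimes1,\qquad L''=1\otimes L_0.$$
Fix an integer $N>25$, to be chosen later. Let $Z$ be the set of $N$th roots of unity. Then $s=1/N$ is admissible. Let
$$K=\bigcup_{\zeta\in Z}I_{\zeta,s/2}.$$
Its arcs have half-length greater than $0.9/N$.

### Little energy can be removed from $v_n$

**Lemma 5.** *Let $Q_n$ be the spectral projection for $\{L'\le n(1-24/N),\ L'+L''\le2n\}$. Then*
$$\sup\{\|Q_nx\eta_n\|:\ x\in\mathcal B(K),\ \|x\|\le1\}\to0.$$

*Proof.* Write $x=\alpha_{Z,s/2}(X)$. For a unit vector $u$ in the range of $Q_n$, put $F(r)=\langle u,\alpha_{Z,r}(X)\eta_n\rangle$.

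By Proposition 2, $F_d$ is a finite sum of products of two correlation functions, one for each copy of $V$. The first factor has the form
$$\langle u_1,Y(a^1,\zeta_1)\cdots Y(a^N,\zeta_N)v_n\rangle,\qquad \operatorname{wt}u_1\le n(1-24/N),\quad\sum_j\operatorname{wt}a^j\le d.$$
Suppose $d<24n/N$, so that $\operatorname{wt}u_1+\sum_j\operatorname{wt}a^j<n$. Expand this rational function in modes and move the modes onto $u_1=(u_1)_{(-1)}\Omega$ by taking adjoints. By Lemma 4, every coefficient vanishes.

Thus $F$ vanishes to order at least $24n/N$ at the origin. The Schwarz lemma and (3) give
$$|F(s/2)|\le2^{-24n/N}e^{(16n+C)/N}.$$
This tends to zero because $24\log2>16$. ∎

### Finite index allows a swap at little energy cost

Let $K_0\subset K$ be the union of the arcs of half-length $0.5/N$ centred at the points of $Z$.

**Lemma 6.** *There are unitaries $\sigma_n\in\mathcal B(K)$ such that:*

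1. *$\sigma_n(x\otimes1)\sigma_n^*=1\otimes x$ for all $x\in\mathcal A(K_0)$;*
2. *the spectral distribution of $(L'+L'')/n$ in the vector $\sigma_n\eta_n$ converges weakly to the point mass at $1$.*

*Proof.* Fix $\zeta\in Z$. Let $K^-\subset K^+$ be the arcs centred at $\zeta$ with half-lengths $0.5/N$ and $0.7/N$, and let $\Sigma$ be the closure of $K^+\setminus K^-$. Put
$$Z'=\{\zeta e^{\pm0.6i/N}\},\qquad r_0=\tan(0.1/N),\qquad O=\bigcup_{w\in Z'}I_{w,r_0}.$$
Thus $O$ consists of two separated arcs and contains $\Sigma$.

*The swap.* Choose a type I factor $\mathcal F$ between $\mathcal A(K^-)$ and $\mathcal A(K^+)$. As in [DL], the flip of $\mathcal F\otimes\mathcal F$ is implemented by a unitary $\sigma\in\mathcal F\otimes\mathcal F\subset\mathcal B(K^+)$.

Write $\sigma^\gamma=\operatorname{Ad}U(\gamma)(\sigma)$, where $U$ now acts diagonally on $H\otimes H$. This depends only on the germ of $\gamma$ near $\Sigma$. Indeed, a diffeomorphism that is trivial near $\Sigma$ is a product of one supported in $K^-$ and one supported outside $K^+$. The first is implemented by $u\otimes u$ with $u\in\mathcal A(K^-)$. So both implementers commute with $\sigma$.

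*Sharpening its edges.* By Proposition 3 and a diagonal argument, we can choose $\delta_n\in(0,1)$ with $\delta_n\to0$ and $n\delta_n\to\infty$ such that
$$\sup_{\|X\|\le1}\big|\langle\eta_n,\alpha_{Z',r_0\delta_n}(X)\eta_n\rangle-\omega(X)\big|\to0.\tag{5}$$
Choose a diffeomorphism $\gamma_n$ that acts on each $I_{w,r_0}$ as $x\mapsto\delta_nx$ in the coordinate $g_{w,1}$. Then
$$\operatorname{Ad}U(\gamma_n)\circ\alpha_{Z',r_0}=\alpha_{Z',r_0\delta_n}.$$
Since $K^-\subset\gamma_nK^-$ and $\gamma_nK^+\subset K^+$, the unitary $\sigma^{\gamma_n}$ lies in $\mathcal B(K^+)$ and implements the flip on $\mathcal B(K^-)$.

*Rotating it.* Fix $t\in\mathbb R$, and let $\rho_n$ be rotation by $t/n$. On a fixed neighbourhood of $\Sigma$, in the coordinates $g_{w,1}$, the map $\gamma_n^{-1}\rho_n\gamma_n$ is, for large $n$,
$$x\mapsto\frac{x-T_n/\delta_n}{1+\delta_nT_nx},\qquad T_n=\tan\frac t{2n}.$$
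This tends smoothly to the identity. Hence there are $\tau_n\to\mathrm{id}$ in $\operatorname{Diff}(S^1)$ with $\rho_n\gamma_n=\gamma_n\tau_n$ near $\Sigma$.

Put $z_n=\sigma^*\sigma^{\tau_n}$, so that $z_n\to1$ strongly. Let $O'$ be the union of the two arcs complementary to $O$. For large $n$, both $\sigma$ and $\sigma^{\tau_n}$ act as the flip on one arc of $O'$ and trivially on the other. Therefore $z_n\in\mathcal B(O')'$.

The inclusion $\mathcal B(O)\subset\mathcal B(O')'$ has index $\mu^2<\infty$. So it has a normal conditional expectation $\mathcal E$ satisfying the Pimsner–Popa inequality $y\le\mu^2\mathcal E(y)$ for $y\ge0$. This is our only use of finite index.

Let $y_n=(z_n-1)^*(z_n-1)$ and write $\mathcal E(y_n)=\alpha_{Z',r_0}(X_n)$. Then $\|X_n\|\le4$, and $\omega(X_n)\to0$ by normality. By (5),
$$\begin{aligned}\|(\sigma^{\rho_n\gamma_n}-\sigma^{\gamma_n})\eta_n\|^2&=\langle\eta_n,\operatorname{Ad}U(\gamma_n)(y_n)\eta_n\rangle\\&\le\mu^2\langle\eta_n,\alpha_{Z',r_0\delta_n}(X_n)\eta_n\rangle\to0.\end{aligned}\tag{6}$$

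*All arcs together.* Let $\sigma_n$ be the product of the unitaries $\sigma^{\gamma_n}$ over $\zeta\in Z$. It satisfies assertion 1. Factors belonging to different $\zeta$ commute, even after small rotations. So telescoping and (6) give
$$e^{it(L'+L'')/n}\sigma_n\eta_n=e^{it}\operatorname{Ad}U(\rho_n)(\sigma_n)\eta_n=e^{it}\sigma_n\eta_n+o(1)$$
for every $t$. Assertion 2 follows from Lévy's continuity theorem. ∎

### The contradiction

Fix a nonzero smooth $2\pi$-periodic function $f_0\ge0$ supported in $(-\tfrac12,\tfrac12)+2\pi\mathbb Z$. Put $f(e^{it})=f_0(Nt)$, which is supported in $K_0$. The numbers
$$\kappa_0=\hat f(0)>0,\qquad\kappa_1=\sum_k|\hat f(k)|$$
do not depend on $N$. Choose $N>25\kappa_1/\kappa_0$.

For $k\ge1$, the operators $L_{\pm k}/k$ and $L_0/k+c(k^2-1)/(24k)$ form a unitary lowest weight representation of $\mathfrak{sl}_2$. The norm formulas in such representations give
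$$\|L_{\pm k}\psi\|\le\|(L_0+ck^2/24+k)\psi\|.$$
Hence the self-adjoint smeared stress tensor $T(f)=\sum_k\hat f(k)L_k$ satisfies
$$\|T(f)\psi\|\le\kappa_1\|L_0\psi\|+C_f\|\psi\|.\tag{7}$$

Put $w_n=\sigma_n\eta_n$ and $T''=1\otimes T(f)$. Since $T(f)$ is affiliated with $\mathcal A(K_0)$, we have $T''w_n=\sigma_n(T(f)v_n\otimes\Omega)$. Consequently
$$\langle w_n,T''w_n\rangle=\kappa_0n,\qquad\|T''w_n\|=O(n).$$
Let $w_n'$ be the projection of $w_n$ onto $\{L''\le25n/N\}$. Lemmas 5 and 6 show that $\|w_n-w_n'\|\to0$. By (7),
$$\kappa_0n=\langle T''w_n',w_n\rangle+o(n),\qquad|\langle T''w_n',w_n\rangle|\le25\kappa_1n/N+C_f.$$
This contradicts the choice of $N$. Theorem A is proved. ∎

## 5. Proof of Theorem B: strong locality

From now on $V$ is simple, unitary and $C_2$-cofinite. No net is assumed to exist. For integers $E\ge1$, write $\|a\|_E=\|P_EY(a,1)P_E\|$. Constants in this section do not depend on $E$.

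**Proposition 7.** *For $a\in V_d$, we have $\|a\|_E=O(E^d)$.*

*Proof.* Define
$$\Gamma_d(E)=\sup\{E^{-k}\|a\|_E:\ k\le d,\ a\in V_k,\ \|a\|=1\}\ge1.$$
Note that $\Gamma_d(E)\le3^d\Gamma_d(3E)$.

Let $\chi$ be the even function that equals $1$ on $[0,1]$, vanishes on $[2,\infty)$, and is linear in between. Put $a^E=\sum_m\chi(m/E)a_m$. This is an integral of rotations of $Y(a,1)$ against the de la Vallée Poussin kernel, whose $L^1$-norm is at most $3$. So $\|P_{E'}a^EP_{E'}\|\le3\|a\|_{E'}$ for every $E'$. The same bound holds if the multiplier $\chi(m/E)$ is translated in $m$.

For $a\in V_k$ and $b\in V_l$, recall that
$$Y(a_{(-1)}b,1)=\sum_{m\le-k}a_mY(b,1)+\sum_{m>-k}Y(b,1)a_m,$$
$$[a_m,b_{m'}]=\sum_{j\ge0}\binom{m+k-1}{j}(a_{(j)}b)_{m+m'}.$$
Write $\approx$ for equality up to an operator of norm $O(E^{k+l}\Gamma_{k+l-1}(E))$. For $k+l\geq1$ we claim that
$$P_EY(a_{(-1)}b,1)P_E\approx P_E\Big(\sum_{-E\le m<0}a_mb^E+\sum_{0\le m\le E}b^Ea_m\Big)P_E\approx P_Ea^Eb^EP_E.\tag{8}$$

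For the first step, commute the finitely many modes with $-k<m<0$ to the left. All intermediate energies are then at most $E$, so the cutoffs change nothing. For the second step, add the normally ordered terms with $E<|m|\le2E$, which vanish between the projections. Then commute the modes with $m\ge0$ to the left. There are $O(E)$ of them, and each contributes $O(\sum_jE^j\|a_{(j)}b\|_E)$. This proves (8).

Since $P_Ea^EP_E=P_EY(a,1)P_E$, unitarity gives $\|a\|_E^2\le\|P_E(a^*)^Ea^EP_E\|$. By (8),
$$\Gamma_d(E)^2\le C\,\Gamma_{2d}(E).\tag{9}$$

Choose $D\ge1$ with $V_n\subset C_2(V)$ for all $n>D$. Such a $V_n$ is spanned by vectors $(L_{-1}a)_{(-1)}b$ with $\operatorname{wt}a+\operatorname{wt}b=n-1$. Commutation with $L_0$ gives $\|L_{-1}a\|_E\le CE\|a\|_E$. The middle and right expressions in (8) therefore give, respectively,
$$\Gamma_n(E)\le CE\max_{k+l=n-1}\Gamma_k(E)\Gamma_l(E),\qquad\Gamma_n(E)\le C\max_{k+l=n-1}\Gamma_k(3E)\Gamma_l(3E).$$

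Put $\Lambda(E)=\max_{1\le k\le D}\Gamma_k(E)^{1/k}$. Induction on $n>D$ yields
$$\Gamma_n(E)\le C_nE^n\Lambda(E)^{n-1},\qquad\Gamma_n(E)\le C_n\Lambda(3^nE)^{n-1}.\tag{10}$$
Choose $p$ with $2^p>D$. Iterating (9) gives $\Gamma_k^{1/k}\le C\,\Gamma_n^{1/n}$ for $n=2^pk$. With $\epsilon=1/(2^pD)$ and $B=3^{2^pD}$, we obtain
$$\Lambda(E)\le CE\,\Lambda(E)^{1-\epsilon},\qquad\Lambda(E)\le C\,\Lambda(BE)^{1-\epsilon},$$
where $C\ge1$.

The first inequality shows that $\Lambda$ grows at most polynomially. Iterating the second gives
$$\Lambda(E)\le C^{1/\epsilon}\Lambda(B^jE)^{(1-\epsilon)^j}\longrightarrow C^{1/\epsilon}\qquad(j\to\infty).$$
So $\Lambda$ is bounded. By (10), every $\Gamma_n$ is bounded. ∎

We now verify the criterion in (Q1). Writing $e^{-sL_0}=\int_0^\infty se^{-sE}P_E\,dE$, Proposition 7 gives, for $a\in V_d$,
$$\|e^{-sL_0}Y(a,1)e^{-s'L_0}\|\le C_d\|a\|\,(1+1/s+1/s')^d.\tag{11}$$

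Fix $u\in V$ and $0<t<1/3$. Let $x\in(0,1)$ be the hyperbolic centre of the disc $2/3+t\mathbb D$. The map $k(z)=(z-x)/(1-xz)$ sends this disc onto $\rho\mathbb D$ for some $\rho<x$. As $t\uparrow1/3$, we have $x\to1$, and evaluating $k$ at $2/3-t$ shows that $1-\rho\sim2(1-x)$.

Define $h\in\operatorname{Aut}\mathbb D$ by $k(2/3+tz)=\rho h(z)$. Möbius covariance gives
$$U(k)\,Y(t^{L_0}v,2/3)u=Y\big((1-x^2)^{L_0}e^{xL_1}u,\,-x\big)\rho^{L_0}\,U(h)v.$$
The weight $d$ component of $(1-x^2)^{L_0}e^{xL_1}u$ has norm $O((1-x)^d)$. For $a\in V_d$, the operator
$$Y(a,-x)\rho^{L_0}=(-x)^{-d}(-x)^{L_0}Y(a,1)(-\rho/x)^{L_0}$$
has norm $O((1-x)^{-d}\|a\|)$ by (11).

Hence $\|Y(t^{L_0}v,2/3)u\|\le C_u\|v\|$ uniformly as $t\uparrow1/3$. Passing to the limit for each $v\in V$ and applying (Q1), we conclude that $V$ is strongly local. ∎

## 6. Proof of Theorem B: rationality

By Section 5, $V=V_{\mathcal A}$ for a net $\mathcal A$, so the notation of Section 3 applies. We may assume $V\ne\mathbb C\Omega$.

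### Torus functions

Let $R=\exp(\sum_{j>0}c_jL_j)$ be Zhu's operator for the coordinate change $z\mapsto e^z-1$. It commutes with $\theta$ and satisfies $e^{L_1}(-1)^{L_0}R=R(-1)^{L_0}$. Thus
$$(Rb)^*=R(-1)^{L_0}\theta b.\tag{12}$$
Put $a\langle z\rangle=\sum_m(Ra)_me^{-mz}$.

Let $W$ be a grading-restricted generalized $V$-module, with projections $e_h$ onto its generalized weight spaces $W_h$. A *symmetric functional* on $W$ is a linear functional $\varphi$ with $\varphi(xy)=\varphi(yx)$ on the algebra generated by the operators $e_ha_me_{h'}$. Pseudo-traces are examples. Write
$$\varphi_\beta(x)=\sum_h\varphi\big(e_hxe^{-\beta(L_0-c/24)}e_h\big),$$
and write $\operatorname{tr}^M_\beta$ when $\varphi$ is the ordinary trace on a module $M$. For $\beta>0$, set $\tilde\beta=4\pi^2/\beta$ and $\lambda=2\pi/(i\beta)$.

**(Q3)** (Zhu [Z] and Miyamoto [Mi]; see [H] for finite length.) There are a module $W$ of finite length with rational weights, and a symmetric functional $\varphi$ on it, such that
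$$\operatorname{tr}^V_\beta\big((Ra)_0\big)=\varphi_{\tilde\beta}\big((R\lambda^{L_0}a)_0\big)\qquad(a\in V,\ \beta>0).\tag{13}$$
Zhu's recursion uses only symmetry of the functional, so it applies to both $\varphi$ and $\operatorname{tr}^V$. It gives two facts.

- The function $\varphi_\beta(a_0b_0)$ is a finite sum of terms $\beta^ke^{-\beta h}$ times convergent power series in $e^{-\beta}$.
- The series $\varphi_\beta(a\langle z\rangle b\langle0\rangle)$ converges for $0<\operatorname{Re}z<\beta$. It extends to an elliptic function with poles only on $\beta\mathbb Z+2\pi i\mathbb Z$. Its Laurent series at $0$ is $\varphi_\beta((RY(a,z)b)_0)$.

Comparing Laurent series, (13) implies the identity of meromorphic functions
$$\operatorname{tr}^V_\beta\big(a\langle z\rangle b\langle0\rangle\big)=\varphi_{\tilde\beta}\big((\lambda^{L_0}a)\langle\lambda z\rangle\,(\lambda^{L_0}b)\langle0\rangle\big).\tag{14}$$

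**(Q4)** ([WY, Main Theorem 1.2].) A simple $C_2$-cofinite VOA is rational if (13) holds with $\varphi$ replaced by a fixed linear combination of the ordinary traces of simple modules.

We verify this hypothesis by proving that $\varphi$ is positive.

### Reflection positivity

**Lemma 8.** *For $x\in\mathcal M$ and $\beta>0$, we have $\operatorname{Tr}(xJxJe^{-\beta L_0})\ge0$.*

*Proof.* Put $r=e^{-\beta/2}$, $\alpha=\operatorname{Ad}U(h_{i,r})$, and $j(y)=\Delta^{1/4}y\Omega$ for $y\in\mathcal M$. Formula (2) and the core property give $r^{L_0}j(y)=j(\alpha(y))$ (see also [BDL]).

Choose a type I factor $\mathcal F$ with $\alpha(\mathcal M)\subset\mathcal F\subset\mathcal M$. The vacuum is cyclic and separating for $\mathcal F$. Put $j_{\mathcal F}(y)=\Delta_{\mathcal F}^{1/4}y\Omega$. By monotonicity of modular operators under inclusions, the formulas
$$S_1j(y)=j_{\mathcal F}(\alpha(y))\quad(y\in\mathcal M),\qquad S_2j_{\mathcal F}(y)=j(y)\quad(y\in\mathcal F)$$
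define contractions. They satisfy $S_2S_1=r^{L_0}$.

Since $e^{-\beta L_0}$ is trace class, Gaussian smoothing lets us assume that $x$ is entire for the modular group. With $\tilde x=\Delta^{-1/4}x\Delta^{1/4}$, we then have $xJxJ\,j(y)=j(\tilde xy\tilde x^*)$.

The trace in question equals that of the trace class operator $S_1\,xJxJ\,r^{L_0}S_2$. This operator sends $j_{\mathcal F}(y)$ to $j_{\mathcal F}(\Psi(y))$, where
$$\Psi(y)=\alpha\big(\tilde x\,\alpha(y)\,\tilde x^*\big)$$
is a completely positive map of $\mathcal F$.

Take matrix units $e_{kl}$ of $\mathcal F$ that diagonalize the vacuum state. The vectors $j_{\mathcal F}(e_{kl})$ form an orthogonal basis of $H$. In this basis the trace is
$$\lim_{m\to\infty}\sum_{k,l\le m}\Psi(e_{kl})_{kl}.$$
Each partial sum is nonnegative, because the operator matrix $(\Psi(e_{kl}))_{k,l\le m}$ is positive. ∎

**Lemma 9.** *For all $a\in V$ and $\tilde\beta>0$, we have $\varphi_{\tilde\beta}(a_0(a^*)_0)\ge0$.*

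*Proof.* Let $v\in V$ and $f\in C_c^\infty(0,\pi)$. The closure $y$ of $\int f(t)\,v\langle it\rangle\,dt$ is affiliated with $\mathcal M$. Apply Lemma 8 to $x_k=y\,1_{[0,k]}(|y|)$.

For $\psi\in V$, we have $x_k\psi\to y\psi$ and $x_k^*\psi\to y^*\psi$, with norms bounded by those of the limits. The energy bounds and the trace class property justify dominated convergence. Since $J=\theta$, we obtain $\operatorname{tr}^V_\beta(y\,\theta y\theta)\ge0$.

Let $G(z)=\operatorname{tr}^V_\beta(v\langle z\rangle(\theta v)\langle0\rangle)$, continued meromorphically. The inequality just proved reads
$$\iint f(t)\overline{f(t')}\,G(i(t+t'))\,dt\,dt'\ge0.$$
Widder's theorem [Wi] says that a continuous function with this positivity property is the two-sided Laplace transform of a positive measure. We apply it to $t\mapsto G(it)$ on $(0,2\pi)$.

Put $a=R\lambda^{L_0}v$, which is an arbitrary element of $V$. Since $\lambda$ is imaginary, (12) gives $a^*=R\lambda^{L_0}\theta v$. By (14),
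$$G(it)=\sum_{m\in\mathbb Z}e^{-2\pi mt/\beta}\,\varphi_{\tilde\beta}\big(a_m(a^*)_{-m}\big)\qquad(0<t<2\pi).$$
This converges absolutely, being the Fourier series of a periodic function holomorphic in a strip. By uniqueness of Laplace transforms, every coefficient is nonnegative. Take $m=0$. ∎

### Positivity forces ordinary traces

Replace $W$ by its direct sum with its conjugate contragredient, and let $\varphi$ be zero on the new summand. Then $W$ has a nondegenerate, possibly indefinite, Hermitian form for which $a_m^\dagger=(a^*)_{-m}$. Distinct generalized weight spaces are orthogonal.

We use a standard consequence of associativity [LL, §4.5]: on a truncation $W_{\le h}$, any product of modes of total degree $m$ agrees with a single mode $a_m$. Hence
$$\mathfrak B_h=\{a_0|_{W_h}:a\in V\}$$
is a finite-dimensional unital algebra with involution $\dagger$. Also, $e_h$ is a polynomial in $L_0$ on $W_{\le h}$. So every element of $\mathfrak B_h$ is realized by a zero mode that vanishes on all lower weights.

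Fix $x\in\mathfrak B_h$. The operator $L_0-h$ is nilpotent, central and Hermitian in $\mathfrak B_h$. We can therefore choose $a(\beta)\in V$, polynomial in $\beta$, whose zero mode vanishes on lower weights and equals $xe^{\beta(L_0-h)/2}$ on $W_h$. By Lemma 9 and the expansion in (Q3),
$$0\le e^{\beta(h-c/24)}\,\varphi_\beta\big(a(\beta)_0\,a(\beta)_0^\dagger\big)=\varphi(xx^\dagger)+o(1)\qquad(\beta\to\infty).$$

Thus $\varphi$ is a positive trace on $\mathfrak B_h$. It factors through the image of its GNS representation, which is a direct sum of matrix algebras. In particular, $\varphi$ vanishes on the nilpotent elements of $\mathfrak B_h$.

Now fix $E$. Let $\mathfrak R_E$ be the finite-dimensional algebra generated by the operators $e_ha_me_{h'}$ with $h,h'\le E$. Then $e_h\mathfrak R_Ee_h=\mathfrak B_h$. If $x$ lies in the Jacobson radical of $\mathfrak R_E$, each $e_hxe_h$ is nilpotent. By symmetry,
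$$\varphi(x)=\sum_h\varphi(e_hxe_h)=0.$$
So $\varphi$ is a linear combination of the irreducible characters of $\mathfrak R_E$.

The module $W_{\le E}$ is faithful for $\mathfrak R_E$. Its composition factors are the nonzero truncations $M_{\le E}$ of the finitely many composition factors $M$ of $W$. Therefore
$$\varphi=\sum_Mc_M\operatorname{tr}^M\quad\text{on }\mathfrak R_E.$$
As $E$ grows, the possible tuples $(c_M)$ form a decreasing family of nonempty affine subspaces of a finite-dimensional space. Hence one tuple works for all $E$.

Thus (13) holds with a linear combination of ordinary traces. By (Q4), $V$ is rational. Theorem B is proved. ∎
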